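# A fully dualizable linear category that is not compactly generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a presentable stable ∞-category that is smooth and proper, hence fully dualizable, but not compactly generated. It is defined over the sphere spectrum and keeps these properties over every nonzero connective commutative ring spectrum, in particular over every field. It consists of equivariant almost sheaves on a self-similar tower of blow-ups of the plane. Over a field, its tensor powers have nonzero K-theory in arbitrarily negative degrees.

## 1. Introduction

Brandenburg, Chirvasitu and Johnson-Freyd [BCJF] conjectured that every dualizable linear category is generated by compact projective objects. Categories of almost modules are counterexamples [S]. Kanda [K], building on Stefanich [S] and a theorem of Roos, proved that every dualizable linear category is a category of almost modules. It is then natural to ask whether *full* dualizability, the finiteness condition in the cobordism hypothesis [L], forces a category to be an actual module category.

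For ordinary linear categories over a field it does [S]. We show that for derived categories it does not.

Let $R$ be a commutative ring spectrum. A functor between presentable stable $R$-linear ∞-categories is *continuous* if it preserves colimits, and *strongly continuous* if it has a continuous right adjoint. A dualizable category $\mathcal C$ is

* *proper* if $\mathrm{ev}:\mathcal C^\vee\otimes_R\mathcal C\to\mathrm{Mod}_R$ is strongly continuous;
* *smooth* if the coevaluation is strongly continuous, that is, if $\mathrm{id}_{\mathcal C}$ is compact in $\mathrm{Fun}^L_R(\mathcal C,\mathcal C)$.

It is *fully dualizable* if it is both smooth and proper.

**Previous results.**

* A fully dualizable category that is compactly generated is the category of modules over a smooth and proper algebra (Toën [T]; see [SAG, Chapter 11]).
* Stefanich [S] classified fully dualizable ordinary linear categories over G-rings, with no compact generation hypothesis. He also proved that *invertible* stable categories over truncated connective rings are compactly generated.
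* Ramzi [R, Conjecture 0.6] conjectured that every smooth category over a commutative ring spectrum has a compact generator.
* Montagnani [M] disproved the analogous statement over a different kind of base, the category of nuclear modules over a non-archimedean field.
* Frolov [F] disproved Ramzi's conjecture with a smooth $\mathbb Q$-linear category. That category is not proper.

To my knowledge, the fully dualizable case was open over every field and over the sphere.

**Theorem A.** *There is a fully dualizable presentable stable ∞-category $\mathcal C$ such that, for every nonzero connective commutative ring spectrum $R$, the fully dualizable $R$-linear category $\mathcal C_R=\mathcal C\otimes\mathrm{Mod}_R$ is not compactly generated.*

By the cobordism hypothesis, over every field there is therefore a framed, fully extended, two-dimensional topological field theory whose value on a point is not the derived category of any dg algebra or small dg category.

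Frolov also announces a smooth proper category for which the telescope conjecture fails [F, Theorem 1.3]. Our example cannot be the kernel of a smashing localization of such a category.

**Corollary B.** *For a field $k$, there is no fully faithful strongly continuous $k$-linear functor from $\mathcal C_k$ to a proper compactly generated category.*

The negative K-groups of smooth proper dg algebras over a field are expected to vanish (see [B, §4]). This fails for fully dualizable categories, with K-theory understood in the sense of Efimov [E].

**Theorem C.** *For every field $k$ and every $n\ge1$, the fully dualizable $k$-linear category $\mathcal C_k^{\otimes n}$ satisfies $K_{-n}(\mathcal C_k^{\otimes n})\neq0$.*

**The idea.** We use a doubly infinite tower of toric blow-ups governed by the Fibonacci recursion. It has a shift symmetry $\sigma$. Over $\mathbb C$, the same combinatorics produces a half Inoue surface, which is compact but not algebraic [I], [O, Chapter 4]. Our category consists of $\sigma$-equivariant complexes that are supported on the toric boundary and have zero derived fibre at the point being blown up infinitely often.

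Two earlier ideas enter. A contracting automorphism can make an idempotent ideal finite in the equivariant sense; this is the mechanism of [F]. Non-algebraicity of a compact space can obstruct the existence of a generator; this appears in [TV] and [M]. The proofs below use neither analytic geometry nor the results of those papers.

## 2. Conventions

The base $\Lambda$ is either the sphere spectrum $\mathbb S$ or a field. Categories and tensor products are $\Lambda$-linear, and $\mathrm{Hom}$ is the $\Lambda$-module of morphisms. Operations are derived unless stated otherwise, and $N/N'$ denotes a cofibre.

Over $\mathbb S$, schemes are spectral schemes. We use the following standard facts [SAG].

* Pushforward along a quasi-compact separated morphism is continuous and satisfies base change and the projection formula.
* For quasi-compact separated $U$, the perfect complexes are compact generators of $\mathrm{QCoh}(U)$, and $\mathrm{QCoh}(U\times U)=\mathrm{QCoh}(U)\otimes\mathrm{QCoh}(U)$.
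* A retract of a compactly generated stable category by continuous functors is dualizable.

An action of $\mathbb Z$ on a category $\mathcal D$ is an autoequivalence $\sigma$. The fixed-point category $\mathcal D^{\mathbb Z}$ consists of objects $M$ with an isomorphism $M\simeq\sigma M$, and
$$\mathrm{Hom}_{\mathcal D^{\mathbb Z}}(M,N)=\mathrm{Hom}_{\mathcal D}(M,N)^{h\mathbb Z}.$$
The forgetful functor $\mathrm{Res}$ is conservative and continuous. Its left adjoint $\mathrm{Ind}$ satisfies $\mathrm{Res}\,\mathrm{Ind}=\bigoplus_n\sigma^n$. It also exhibits $\mathcal D^{\mathbb Z}$ as the coinvariants of the action in presentable categories.

We use two formal observations.

**Lemma 2.1.** *A continuous functor $g$ on $(\mathcal D^{\mathbb Z})^{\otimes d}$ is strongly continuous if $g\circ\mathrm{Ind}^{\otimes d}$ is.*

*Proof.* The right adjoint of the composite is $\mathrm{Res}^{\otimes d}\circ g^R$. The functor $\mathrm{Res}^{\otimes d}$ is continuous, and it is conservative because the image of $\mathrm{Ind}^{\otimes d}$ generates. Hence it detects whether $g^R$ preserves colimits. ∎

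**Lemma 2.2.** *Let $\mathsf P$ be the ordered set $\mathbb Z$, its opposite, or the zigzag*
$$\cdots\to[0,0]\leftarrow[0,1]\to[1,1]\leftarrow[1,2]\to\cdots.$$
*Let $H:\mathsf P\to\mathrm{Mod}_\Lambda$ be a translation-invariant diagram. Then $(\lim H)^{h\mathbb Z}$ is, naturally in $H$, the equalizer of two maps between two values of $H$.*

*Proof.* It is the limit over the quotient category $\mathsf P/\mathbb Z$. This is the free category on one loop in the first two cases, and on two parallel arrows in the third. ∎

An *equivariant sequence* in $\mathcal D$ is the sequence of translates $P_n=\sigma^nP_0$ determined by a map $P_0\to\sigma^{\pm1}P_0$. Its colimit is an object of $\mathcal D^{\mathbb Z}$. Applying Lemma 2.2 to $H_n=\mathrm{Hom}(P_n,M)$ gives:

$$\text{if }P_0\text{ is compact in }\mathcal D,\text{ then }\operatorname{colim}P_n\text{ is compact in }\mathcal D^{\mathbb Z}.\tag{2.1}$$

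## 3. The construction

### 3.1. The tower

Define $v_n\in\mathbb Z^2$ for all $n\in\mathbb Z$ by
$$v_0=(1,0),\qquad v_1=(0,1),\qquad v_{n+2}=v_n+v_{n+1}.$$
Consider the regular cones $\tau_n=\langle v_n,v_{n+1}\rangle$ and $\rho_n=\langle v_n,v_{n+2}\rangle$. The vector $v_{n+2}$ subdivides $\tau_n$ into $\rho_n$ and $\tau_{n+1}$.

For $a\le m$, let $U_{a,m}$ be the toric surface with maximal cones $\rho_a,\dots,\rho_{m-1},\tau_m$. It is glued from spectra of monoid algebras over $\Lambda$, which also makes sense for $\Lambda=\mathbb S$. In particular $U_{m,m}=\mathbb A^2$. We write $q_m$ for its origin.

There are open embeddings $U_{a+1,m}\subset U_{a,m}$. Put
$$Y_m=\bigcup_{a\le m}U_{a,m}.$$
This scheme is separated but not quasi-compact. Let $j:T\to Y_m$ be its open torus.

Subdivision gives a map $\pi:Y_{m+1}\to Y_m$, the toric blow-up of $q_m$, and $\pi(q_{m+1})=q_m$. The preimage of $U_{a,a}\subset Y_a$ in $Y_m$ is $U_{a,m}$. The lattice automorphism $v_n\mapsto v_{n+1}$ gives compatible isomorphisms $Y_m\simeq Y_{m+1}$. We write $\sigma$ for transport along them.

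We have $\pi_*\mathcal O=\mathcal O$. Over a field or over $\mathbb Z$ this is classical. Over $\mathbb S$ it follows by tensoring with $\mathbb Z$, because both sides are locally bounded below. Hence $\pi^*$ and $(\pi\times\pi)^*$ are fully faithful.

For $d=1,2$, form the colimit of presentable symmetric monoidal categories
$$\mathcal Q_d=\operatorname*{colim}_{m\to+\infty}\mathrm{QCoh}(Y_m^d),\qquad \mathcal Q=\mathcal Q_1.$$
The group $\mathbb Z$ acts through $\sigma$, diagonally when $d=2$.

This colimit is also the limit along the continuous pushforward functors. So an object $M$ has components $M_m\in\mathrm{QCoh}(Y_m^d)$. The functor $M\mapsto M_m$ is continuous, and its left adjoint is fully faithful. We regard $\mathrm{QCoh}(Y_m^d)$ as a subcategory of $\mathcal Q_d$, so that $M=\operatorname{colim}_mM_m$.

### 3.2. Divisors

For $a<m$, let $E_a$ be the pullback to $Y_m$ of the exceptional divisor of $Y_{a+1}\to Y_a$. Its support $|E_a|$ is the preimage of $q_a$. It is closed in $Y_m$, contained in $U_{a,m}$, and proper over the base. We have $\sigma E_a=E_{a+1}$.

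Let $f_1=f_2=1,\ f_3=2,\dots$ be the Fibonacci numbers, and put $f_i=0$ for $i\le0$. The support function of $E_a$ is $\min(\alpha,\beta)$ at $\alpha v_a+\beta v_{a+1}\in\tau_a$, and it vanishes outside $\tau_a$. Therefore
$$\mathrm{mult}_{v_n}(E_a)=f_{n-a-1}.\tag{3.1}$$
Since $f_i\ge f_{i-1}$ and $f_i\ge2f_{i-2}$, we obtain
$$E_a\ge E_{a+1},\qquad E_a\ge2E_{a+2}.\tag{3.2}$$

A torus-invariant divisor $D$ defines a line bundle $\mathcal O(D)$. On the chart of a cone, it is the $\Lambda$-linearization of the set of characters $u$ such that $\langle u,v\rangle\ge-\mathrm{mult}_vD$ for each primitive generator $v$ of the cone. Linearization of sets is symmetric monoidal. Thus, also over $\mathbb S$, the assignment $D\mapsto\mathcal O(D)$ is a symmetric monoidal functor on the ordered group of invariant divisors, compatible with pullback and with $\sigma$. Write $F(D)=F\otimes\mathcal O(D)$.

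Define equivariant objects of $\mathcal Q$, with maps $I\to\mathcal O\to J$, by
$$I=\operatorname*{colim}_{a\to+\infty}\mathcal O(-E_a),\qquad J=\operatorname*{colim}_{a\to-\infty}\mathcal O(E_a).$$
By (3.2), $-2E_a\le-E_a\le-2E_{a+2}$. Cofinality gives $I\otimes I\simeq I$.

By (3.1), the multiplicity of $E_a$ along each boundary divisor tends to infinity as $a\to-\infty$. Hence $J=j_*\mathcal O_T$ on every $Y_m$. In particular $J\otimes J\simeq J\simeq I\otimes J$.

**Definition 3.1.** Put
$$\mathcal T=\{F\in\mathcal Q: J\otimes F=0\},\qquad
\mathcal A=\{F\in\mathcal T: I\otimes F\xrightarrow{\ \sim\ }F\},\qquad
\mathcal C_\Lambda=\mathcal A^{\mathbb Z}.$$

For a field $k$, tensoring a category with $\mathrm{Mod}_k$ amounts to taking $k$-modules in it. This commutes with every step above, so
$$\mathcal C_k\simeq\mathcal C_{\mathbb S}\otimes\mathrm{Mod}_k.\tag{3.3}$$
The category of Theorem A is $\mathcal C_{\mathbb S}$. From now on we abbreviate $\mathcal C_\Lambda$ to $\mathcal C$.

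### 3.3. Small objects and duality

Call an object of $\mathcal Q_d$ *small* if it is a perfect complex on some $Y_m^d$ supported on $|E_a|^d$ for some $a<m$. Small objects are stable under $\sigma^{\pm1}$, duals, cones, retracts, and tensoring with perfect complexes. Let $\mathcal T_2\subset\mathcal Q_2$ consist of the objects annihilated by tensoring with $J\boxtimes\mathcal O$ and by tensoring with $\mathcal O\boxtimes J$.

**Lemma 3.2.**

1. *Small objects are compact in $\mathcal Q_d$. If $F$ is small, then $\Gamma(F)=\mathrm{Hom}(\mathcal O,F)$ is a perfect $\Lambda$-module.*
2. *The small objects of $\mathcal Q$ generate $\mathcal T$.*
3. *The external product is an equivalence $\mathcal T\otimes\mathcal T\simeq\mathcal T_2$.*

*Proof.* (1) Let $F$ be perfect on $Y_m^d$ and supported on $|E_a|^d$. Then $\mathrm{Hom}(F,M)=\mathrm{Hom}(F,M_m)$ can be computed on the quasi-compact open set $U_{a,m}^d$. It is therefore continuous in $M$.

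Over a field or over $\mathbb Z$, perfectness of $\Gamma(F)$ is finiteness of coherent cohomology with proper support. Over $\mathbb S$, it follows that $\Gamma(F)$ is a bounded below spectrum with finitely generated total integral homology. Such a spectrum is finite.

(2) Small objects lie in $\mathcal T$. For $F\in\mathcal T$ we have
$$F[1]=F\otimes(J/\mathcal O)=\operatorname*{colim}_{a\to-\infty,\ m\to+\infty}F_m\otimes(\mathcal O(E_a)/\mathcal O).$$
A term with $a<m$ is supported on $|E_a|$, so it is the pushforward of its restriction to $U_{a,m}$. Write $F_m|_{U_{a,m}}$ as a colimit of perfect complexes $P$. The pushforward of each $P\otimes(\mathcal O(E_a)/\mathcal O)$ is small.

(3) The external product takes pairs of small objects to compact objects, and it is fully faithful on these by the Künneth formula. Hence it is fully faithful. Its image lies in $\mathcal T_2$. The argument of (2), applied in both variables, shows that the image is all of $\mathcal T_2$, since external products generate $\mathrm{QCoh}(U_{a,m}^2)$. ∎

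The inclusion $i:\mathcal A\to\mathcal T$ has the continuous equivariant right adjoint $r=I\otimes-$. Thus $\mathcal C$ is a retract of $\mathcal T^{\mathbb Z}$. The latter is compactly generated by the objects $\mathrm{Ind}\,F$ with $F$ small. Hence **$\mathcal C$ is dualizable**.

We make its duality explicit. Let $\Gamma_c:\mathcal T\to\mathrm{Mod}_\Lambda$ be the continuous functor that agrees with $\Gamma$ on small objects. The duality $F\mapsto F^\vee$ on small objects gives an equivariant equivalence $\mathcal T^\vee\simeq\mathcal T$, with pairing $\Gamma_c(F\otimes G)$.

Continuous functionals on $\mathcal A$ correspond to those functionals on $\mathcal T$ that vanish on $(\mathcal O/I)\otimes\mathcal T$. The functional $\Gamma_c(F\otimes-)$ has this property exactly when $F\otimes\mathcal O/I=0$. So the same pairing gives $\mathcal A^\vee\simeq\mathcal A$.

Since $\mathcal C$ is the category of coinvariants of $\mathcal A$, we get $\mathcal C^\vee=(\mathcal A^\vee)^{\mathbb Z}\simeq\mathcal C$. The pairing satisfies $\mathrm{ev}(M,\mathrm{Ind}\,G)=\Gamma_c(\mathrm{Res}\,M\otimes G)$. In particular,
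$$\mathrm{ev}(\mathrm{Ind}\,F,\mathrm{Ind}\,G)=\bigoplus_{n\in\mathbb Z}\Gamma_c(\sigma^nF\otimes G)\qquad(F,G\in\mathcal A).\tag{3.4}$$

## 4. Properness

**Lemma 4.1.** *Let $d\in\{1,2\}$, and let $B:\mathcal T^{\otimes d}\to\mathrm{Mod}_\Lambda$ be continuous. Suppose that, for all small $F_1,\dots,F_d$ and all $m$, the map*
$$B(F_1,\dots,F_d)\to B(F_1(E_m),\dots,F_d(E_m))$$
*factors through a perfect module. Then the restriction of $B$ to $\mathcal A^{\otimes d}$ is strongly continuous.*

*Proof.* The right adjoint of the restriction, viewed as a functor to $\mathcal T^{\otimes d}$, is $W\mapsto I^{\boxtimes d}\otimes B^R(W)$. We test it against the compact generators $F_1\boxtimes\dots\boxtimes F_d$:
$$\mathrm{Hom}\big(F_1\boxtimes\dots\boxtimes F_d,\ I^{\boxtimes d}\otimes B^R(W)\big)=\operatorname*{colim}_{m\to+\infty}\mathrm{Hom}(B_m,W),$$
where $B_m=B(F_1(E_m),\dots,F_d(E_m))$.

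By (3.2), the map $F_i(E_{m+2})\to F_i(E_m)$ factors through $F_i(2E_{m+2})$. Applying the hypothesis to the small objects $F_i(E_{m+2})$, we see that $B_{m+2}\to B_m$ factors through a perfect module. Hence the displayed colimit commutes with direct sums in $W$. ∎

**Proposition 4.2.** *The category $\mathcal C$ is proper.*

*Proof.* By (3.4) and Lemma 2.1, it suffices to verify the hypothesis of Lemma 4.1 for
$$B(F,G)=\bigoplus_n\Gamma_c(\sigma^nF\otimes G).$$
Let $F$ and $G$ be small. They are compact and $F\otimes J=G\otimes J=0$. So there is an $a$ for which both maps $F\to F(E_a)$ and $G\to G(E_a)$ are null.

Fix $m$. The $n$-th summand of $B(F,G)\to B(F(E_m),G(E_m))$ is obtained by applying $\Gamma$ to
$$\sigma^nF\otimes G\to(\sigma^nF\otimes G)(E_{m+n}+E_m).$$

* If $n\ge m-a$, then $E_{a+n}\le E_m$. The map is null because $\sigma^nF\to(\sigma^nF)(E_{a+n})$ is null.
* If $n\le a-m$, then $E_a\le E_{m+n}$. The map is null because $G\to G(E_a)$ is null.

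Only finitely many summands remain, and each has perfect source by Lemma 3.2(1). ∎

## 5. Smoothness

Let $\Delta^*:\mathcal Q_2\to\mathcal Q$ be restriction to the diagonal. Its right adjoint has components $(\Delta_*N)_m=\Delta_{m*}N_m$, where $\Delta_m$ is the diagonal of $Y_m$. Put
$$K=\Delta_*\mathcal O=\operatorname*{colim}_{m\to+\infty}K_m,\qquad K_m=\Delta_{m*}\mathcal O.$$
The $K_m$ form an equivariant sequence. Each $K_m$ is perfect on $Y_m^2$: it vanishes off the diagonal, and on the square of a chart $\mathbb A^2$ it is the Koszul complex of $x-x',\,y-y'$.

The map $Y_m\to Y_{m-1}$ is an isomorphism over the complement of $q_{m-1}$. By base change,
$$K_m/K_{m-1}\text{ is supported on }|E_{m-1}|^2.\tag{5.1}$$
Taking the colimit of the projection formulas for the $\Delta_m$ gives natural, hence equivariant, isomorphisms
$$\Delta_*N\simeq K\otimes(N\boxtimes\mathcal O)\simeq K\otimes(\mathcal O\boxtimes N).\tag{5.2}$$

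To handle the failure of quasi-compactness, let $A_a\in\mathcal Q_2$ be the pushforward of $\mathcal O$ along $U_{a,a}^2\subset Y_a^2$. On $Y_m^2$, for $m\ge a$, it is the pushforward of $\mathcal O$ from $U_{a,m}^2$. The restriction maps $A_a\to A_{a+1}$ form an equivariant sequence under $\mathcal O$.

For $P$ perfect on $Y_m^2$ and $a\le m$, the projection formula gives
$$\mathrm{Hom}(P,A_a\otimes M)=\mathrm{Hom}_{U_{a,m}^2}(P,M_m).$$
This has three consequences.

* **(a)** The functor $M\mapsto\mathrm{Hom}(P,A_a\otimes M)$ is continuous.
* **(b)** $\mathrm{Hom}(P,M)=\lim_{a\to-\infty}\mathrm{Hom}(P,A_a\otimes M)$.
* **(c)** If the support of $P$ lies in $U_{a,m}^2$, then $\mathrm{Hom}(P,M)\simeq\mathrm{Hom}(P,A_a\otimes M)$.

**Proposition 5.1.** *The objects $\Delta_*(\mathcal O/I)$, $\Delta_*\mathcal O$ and $\Delta_*J$ are compact in $\mathcal Q_2^{\mathbb Z}$.*

*Proof.* **The object $\Delta_*(\mathcal O/I)$.** By (5.2), it is the colimit, as $m\to+\infty$, of the equivariant sequence
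$$K_m\otimes\big((\mathcal O/\mathcal O(-E_m))\boxtimes\mathcal O\big).$$
This term is perfect on $Y_{m+1}^2$. It is supported on pairs of points that have the same image in $Y_m$ and whose first member lies over $q_m$. So it is supported on $|E_m|^2$, and it is small. Now apply (2.1).

**The object $\Delta_*\mathcal O$.** For $M\in\mathcal Q_2^{\mathbb Z}$ and an integer interval $[a,m]$, put
$$H[a,m]=\mathrm{Hom}(K_m,A_a\otimes M).$$
This is a translation-invariant diagram, with maps from each interval to its subintervals. By (b), its limit is $\mathrm{Hom}(K,M)$.

Suppose that $m-a\ge2$. By (5.1), the support of $K_m/K_{m-1}$ lies in $U_{a+1,m}^2$. By (c), the square
$$\begin{array}{ccc}H[a,m]&\longrightarrow&H[a+1,m]\\ \downarrow&&\downarrow\\ H[a,m-1]&\longrightarrow&H[a+1,m-1]\end{array}$$
induces an isomorphism on vertical fibres, so it is cartesian. By induction,
$$H[a,m]\simeq H[a,a+1]\times_{H[a+1,a+1]}\cdots\times_{H[m-1,m-1]}H[m-1,m].$$
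Thus $H$ is right Kan extended from the zigzag of intervals of length at most one, and its limit can be computed on that zigzag. Lemma 2.2 gives
$$\mathrm{Hom}(K,M)^{h\mathbb Z}\simeq\mathrm{eq}\big(H[0,1]\rightrightarrows H[0,0]\big).$$
By (a), this is continuous in $M$.

**The object $\Delta_*J$.** Put
$$L_n=K_n^\vee\otimes(\mathcal O(E_n)\boxtimes\mathcal O).$$
These perfect complexes form an equivariant sequence with maps $L_n\to L_{n-1}$. Let $L$ be its colimit as $n\to-\infty$. By (b) and cofinality of the diagonal,
$$\mathrm{Hom}(L,M)=\lim_{n,a\to-\infty}\mathrm{Hom}(L_n,A_a\otimes M)=\lim_{n\to-\infty}\mathrm{Hom}(L_n,A_n\otimes M).$$
For equivariant $M$, the last tower is translation-invariant. By Lemma 2.2 and (a), $L$ is compact in $\mathcal Q_2^{\mathbb Z}$.

It remains to compare $L$ with $\Delta_*J$. Again by cofinality,
$$L=\operatorname*{colim}_{n\to-\infty}K_n^\vee\otimes(J\boxtimes\mathcal O).$$
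Since $K_n^\vee$ is supported on the diagonal of $Y_n$, each term is a module over the idempotent algebra $J\boxtimes J$. Hence so is $L$, and so is $\Delta_*J$ by (5.2).

Restriction to the torus identifies such modules with $\mathrm{QCoh}(T\times T)$, equivariantly. It takes $\Delta_*J$ to the structure sheaf $K_T$ of the diagonal, and it takes $L$ to $K_T^\vee$.

Let $e$ be the unit section of $T$, and let $\delta:T\times T\to T$ be the difference map. Both are equivariant, and $K_T=\delta^*e_*\Lambda$. We have
$$(e_*\Lambda)^\vee=e_*\ell,\qquad \ell=\mathrm{Hom}_T(e_*\Lambda,\mathcal O_T).$$
The Koszul resolution shows that the underlying module of $\ell$ is $\Lambda[-2]$. So $\ell$ is invertible in $\mathrm{Mod}_\Lambda^{\mathbb Z}$, and $L\simeq\Delta_*J\otimes_\Lambda\ell$ equivariantly. Tensoring with $\ell$ is an autoequivalence of $\mathcal Q_2^{\mathbb Z}$, so $\Delta_*J$ is compact. ∎

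**Proposition 5.2.** *The category $\mathcal C$ is smooth.*

*Proof.* Put $\Theta=\mathrm{fib}(I\to J)$. It is built equivariantly from $\mathcal O/I$, $\mathcal O$ and $J$ by taking two fibres. By Proposition 5.1, $\Delta_*\Theta$ is compact in $\mathcal Q_2^{\mathbb Z}$. Since $\Theta\otimes J=0$, formula (5.2) shows that $\Delta_*\Theta$ lies in $\mathcal T_2$. It is therefore compact in $\mathcal T_2^{\mathbb Z}$.

Lemma 3.2(3) and the self-duality of $\mathcal T$ give an equivalence
$$\mathcal T_2\simeq\mathrm{Fun}^L(\mathcal T,\mathcal T),\qquad X\mapsto\Phi_X.$$
It is equivariant for the conjugation action on functors. It is characterized by
$$\mathrm{Hom}(G,\Phi_XF)=\mathrm{Hom}(F^\vee\boxtimes G,X)$$
for small $F$ and $G$. For $X=\Delta_*\Theta$, the right side is
$$\mathrm{Hom}(F^\vee\otimes G,\Theta)=\mathrm{Hom}(G,F\otimes\Theta)=\mathrm{Hom}(G,F\otimes I).$$
These isomorphisms are compatible with $\sigma$. Hence $ir=I\otimes-$ is compact in $\mathrm{Fun}^L(\mathcal T,\mathcal T)^{\mathbb Z}$.

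The functor $\Psi\mapsto i\Psi r$ embeds $\mathrm{Fun}^L(\mathcal A,\mathcal A)$ in $\mathrm{Fun}^L(\mathcal T,\mathcal T)$. It is fully faithful, continuous and equivariant. So $\mathrm{id}_{\mathcal A}$ is compact in $\mathrm{Fun}^L(\mathcal A,\mathcal A)^{\mathbb Z}$.

Finally, $\mathcal C$ is the category of coinvariants of $\mathcal A$. Postcomposition with $\mathrm{Ind}$ therefore gives a functor
$$\mathrm{Fun}^L(\mathcal A,\mathcal A)^{\mathbb Z}\to\mathrm{Fun}^L(\mathcal A,\mathcal C)^{\mathbb Z}\simeq\mathrm{Fun}^L(\mathcal C,\mathcal C)$$
that takes $\mathrm{id}_{\mathcal A}$ to $\mathrm{id}_{\mathcal C}$. Its right adjoint is induced by postcomposition with $\mathrm{Res}$, and is continuous. Hence $\mathrm{id}_{\mathcal C}$ is compact. ∎

## 6. Failure of compact generation

In this section $\Lambda=k$ is a field.

The cocharacter $v_n$ extends to toric maps $\gamma_n:\operatorname{Spec}k[t]\to Y_m$, compatible as $m$ varies. They give continuous symmetric monoidal functors $\gamma_n^*:\mathcal Q\to\mathrm{Mod}_{k[t]}$, with $\gamma_n^*=\gamma_0^*\sigma^{-n}$. By (3.1),
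$$\gamma_n^*\mathcal O(-E_a)=t^{f_{n-a-1}}k[t],\qquad\gamma_n^*I=k[t],\qquad\gamma_n^*J=k[t^{\pm1}].\tag{6.1}$$

Put $V=\gamma_0^*\circ\mathrm{Res}:\mathcal T^{\mathbb Z}\to\mathrm{Mod}_{k[t]}$. Its values have $t$-power torsion cohomology, and
$$V(\mathrm{Ind}\,F)=\bigoplus_n\gamma_n^*F.$$

**Lemma 6.1.** *If $M$ is compact in $\mathcal C$, then $H^0V(M)$ is an artinian $k[t]$-module.*

*Proof.* We apply Lemma 4.1 to $B(F)=\bigoplus_n\gamma_n^*F\otimes_{k[t]}k$. Let $F$ be small and supported on $|E_a|$, and fix $m$.

* If $n\le a+1$, the image of $\gamma_n$ misses $|E_a|$, so the $n$-th summand is zero.
* If $n\ge m+2$, the section $\mathcal O\to\mathcal O(E_m)$ vanishes at $\gamma_n(0)$, so $B(F)\to B(F(E_m))$ is zero on the $n$-th summand.

The finitely many remaining summands are perfect. By Lemmas 4.1 and 2.1, the functor $V(-)\otimes_{k[t]}k$ is strongly continuous on $\mathcal C$. In particular it preserves compact objects.

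The kernel of $t$ on $H^0V(M)$ is a quotient of $H^{-1}(V(M)\otimes_{k[t]}k)$, so it has finite dimension $s$. As $H^0V(M)$ is $t$-power torsion, it embeds in the artinian module $(k[t^{\pm1}]/k[t])^s$. ∎

**Proposition 6.2.** *The category $\mathcal C_k$ is not compactly generated.*

*Proof.* Let $F=\mathcal O/\mathcal O(-E_0)$, a small object. The map $\mathcal O(-E_2)\to I$ induces
$$g:\mathrm{Ind}(F(-E_2))\to\mathrm{Ind}(F\otimes I).$$
Its source is compact in $\mathcal T^{\mathbb Z}$, and its target lies in $\mathcal C$.

Suppose that $\mathcal C$ is compactly generated. Then the target is a filtered colimit of compact objects of $\mathcal C$, and $g$ factors through one of them. By Lemma 6.1, the image of $H^0V(g)$ is a subquotient of an artinian module, hence artinian.

But by (6.1), this image is
$$\bigoplus_{n\in\mathbb Z}\ t^{f_{n-3}}k[t]\,\big/\,t^{f_{n-1}}k[t].$$
Every summand with $n\ge2$ is nonzero. An infinite direct sum of nonzero modules is not artinian, a contradiction. ∎

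**Proof of Theorem A.** By Propositions 4.2 and 5.2, $\mathcal C_{\mathbb S}$ is fully dualizable. Base change preserves duality data and continuous adjunctions, so every $\mathcal C_R$ is fully dualizable over $R$.

A nonzero connective $R$ admits a map to a field $k$, namely a residue field of $\pi_0R$. If $\mathcal C_R$ were compactly generated, its base change to $k$ would be too. This contradicts (3.3) and Proposition 6.2. ∎

**Proof of Corollary B.** Let $h:\mathcal C_k\to\mathcal B$ be such a functor. Its transpose $h^\vee:\mathcal B^\vee\to\mathcal C_k^\vee$ is a composite of $\mathrm{coev}_{\mathcal C_k}$, $h$ and $\mathrm{ev}_{\mathcal B}$, each tensored with identity functors. So $h^\vee$ is strongly continuous. It is also essentially surjective, because $h^Rh\simeq\mathrm{id}$ gives $h^\vee(h^R)^\vee\simeq\mathrm{id}$.

Since $\mathcal B^\vee$ is compactly generated, so is $\mathcal C_k^\vee\simeq\mathcal C_k$. This contradicts Proposition 6.2. ∎

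## 7. Negative K-theory

We continue to work over a field $k$. We use Efimov's theorem [E] that nonconnective K-theory extends from compactly generated to dualizable categories so that short exact sequences go to fibre sequences. Here a short exact sequence consists of a localization with continuous fully faithful right adjoint, together with its kernel. For a compactly generated category, $HH$ denotes the Hochschild homology over $k$ of its compact objects.

Let $p^*:\mathcal Q\to\mathrm{Mod}_k$ be the fibre at the compatible points $q_m$. Its right adjoint has components $(p_*W)_m=q_{m*}W$, so it is continuous.

**Lemma 7.1.** *The functor $p^*$ induces a short exact sequence*
$$\mathcal C\to\mathcal T^{\mathbb Z}\to\mathrm{Mod}_k^{\mathbb Z}=\mathrm{Mod}_{k[z^{\pm1}]}.$$

*Proof.* The divisor $E_a-E_{a+2}\ge E_{a+2}$ passes through $q_m$ for large $m$. So $p^*I=0$, and adjunction gives a map $\mathcal O/I\to p_*k$.

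This map is an isomorphism. Indeed, for $a\ge m$, the $m$-th component of $\mathcal O/\mathcal O(-E_a)$ is $q_{m*}k$, compatibly with the maps from $\mathcal O$, because $\Gamma(\mathbb P^1,\mathcal O)=k$.

Hence $p_*$ lands in $\mathcal T$ and is fully faithful. The projection formula $p_*p^*F\simeq F\otimes\mathcal O/I$ holds for small $F$, and by continuity for all $F\in\mathcal T$. Thus $p^*|_{\mathcal T}$ is a localization with kernel $\mathcal A$. Now pass to fixed points. ∎

**Lemma 7.2.** *The element $1\in HH_0(k[z^{\pm1}])$ is not in the image of $HH_0(\mathcal T^{\mathbb Z})$.*

*Proof.* The compact objects of $\mathcal T$ form the filtered union of the categories $\mathrm{Perf}_{|E_a|}(U_{a,m})$, as $a\to-\infty$ and $m\to+\infty$.

First, $p^*:HH_0(\mathcal T)\to k$ is zero. On the term indexed by $(a,m)$, it factors through $HH_0(U_{m,m})=k[x,y]$. The image in this ring consists of functions that vanish on the torus, so it is zero.

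Second, $HH_{-1}(\mathcal T)=0$. By the Hochschild–Kostant–Rosenberg filtration, which exists in every characteristic, it suffices to prove
$$\operatorname*{colim}_{a,m}H^{i+1}_{|E_a|}(U_{a,m},\Omega^i)=0\qquad(i=0,1,2).$$
Let $b:U_{a,m}\to U_{a,a}=\mathbb A^2$ be the blow-down. For $i=0$ each term vanishes, because $Rb_*\mathcal O=\mathcal O$ and $H^1_{q_a}(\mathbb A^2,\mathcal O)=0$. For $i=2$ each term vanishes by dimension.

For $i=1$, we have $R^0b_*\Omega^1=\Omega^1$ and $R^2b_*\Omega^1=0$, while $R^1b_*\Omega^1$ is supported at $q_a$. By the Leray spectral sequence, the term is a quotient of $H^2_{q_a}(\mathbb A^2,\Omega^1)$. This space has basis
$$x^{-\alpha}y^{-\beta}dx,\quad x^{-\alpha}y^{-\beta}dy\qquad(\alpha,\beta\ge1).$$
Its torus weights are therefore nonzero lattice points of $-\tau_a^\vee$.

The transition maps preserve weights, and the cones $\tau_a^\vee$ shrink as $a\to-\infty$. No nonzero lattice point $u$ lies in all of them. Otherwise the nonnegative integers $c_n=\langle u,v_n\rangle$ would satisfy $c_{n+2}\ge2c_n$ for all $n$, forcing $c_n=0$ for $n\ll0$ and hence $u=0$. So the colimit vanishes.

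Finally, $\mathcal T^{\mathbb Z}$ is generated by the crossed product category, whose morphisms are
$$\mathrm{Hom}(\mathrm{Ind}\,F,\mathrm{Ind}\,G)=\bigoplus_n\mathrm{Hom}(F,\sigma^nG)$$
for small $F$ and $G$. By the standard decomposition for crossed products (cf. [GJ]), $HH(\mathcal T^{\mathbb Z})$ is naturally $\mathbb Z$-graded, with zeroth graded piece $HH(\mathcal T)_{h\mathbb Z}$. Since $HH_{-1}(\mathcal T)=0$, the group $HH_0(\mathcal T)$ surjects onto $\pi_0$ of this piece. By the first step, this piece maps to zero in $HH_0(k[z^{\pm1}])$. The map respects the grading, so $1$ is not in its image. ∎

**Proof of Theorem C.** Put
$$W=\mathrm{fib}\big(HH(\mathcal T^{\mathbb Z})\to HH(k[z^{\pm1}])\big).$$
By Lemma 7.2, the class $w=\partial(1)\in\pi_{-1}W$ is nonzero.

Tensoring with a dualizable category preserves short exact sequences. By Lemma 7.1, $K(\mathcal C^{\otimes n})$ is therefore the total fibre of the $n$-cube obtained by applying $K$ to the $n$-fold tensor power of the arrow $\mathcal T^{\mathbb Z}\to\mathrm{Mod}_{k[z^{\pm1}]}$.

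All vertices of this cube of categories are compactly generated. The Dennis trace maps the total fibre to the total fibre of the corresponding cube of Hochschild complexes. By the Künneth formula, the latter is $W^{\otimes n}$.

The class of the free module of rank one at the terminal vertex has an iterated boundary in $K_{-n}(\mathcal C^{\otimes n})$. Its trace is $\pm w^{\otimes n}$, which is nonzero because $k$ is a field. ∎
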